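\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\bem#1{\textbf{#1}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\mm{{\mathfrak m}}
\def\bb{{\mathfrak b}}
\def\TT{{\mathcal T}}
\def\Ch{\check C}
\def\minus{\smallsetminus}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Stanley's decomposition conjecture for multigraded modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a finitely generated $\NN^n$-graded algebra over a field
$k=R_0$, and let $M$ be a finitely generated $\ZZ^n$-graded $R$-module.
Stanley conjectured in 1982 that $M$ is, as a vector space, a finite
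direct sum of free cyclic modules over graded polynomial subalgebras
of~$R$, each of dimension at least the depth of~$M$.  His further
prediction, that in the standard graded case the subalgebras can be
generated in degree one, is known to be false \cite{DGKM}.  We prove
the main assertion of the conjecture for all $R$, $M$ and~$k$.  The
proof also shows that every Cohen--Macaulay simplicial complex has a
partitionable subdivision.
\end{abstract}
\maketitle

\section{Introduction}

In his work on linear Diophantine equations, Stanley
\cite[Conjecture~5.1]{Sta82} proposed a structure theorem for a
finitely generated $\ZZ^n$-graded module $M$ over a finitely generated
$\NN^n$-graded algebra~$R$ with $R_0=k$.  It asks for a finite direct
sum decomposition of vector spaces
\[
  M \;=\; \eta_1S_1\oplus\cdots\oplus\eta_rS_r,
  \qquad \dim S_i\geq\depth M,
\]
in which $\eta_i\in M$ is homogeneous, $S_i\subseteq R$ is generated by
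algebraically independent homogeneous elements, and $\eta_iS_i$ is free
over~$S_i$.  For $n=1$ such decompositions come from homogeneous
regular sequences; see Rees \cite{Rees} and Baclawski and Garsia
\cite{BG}.  For $n>1$, even a Cohen--Macaulay module of large dimension
may admit no homogeneous nonzerodivisor of positive degree.  Stanley
verified the conjecture for normal semigroup rings and for certain
Cohen--Macaulay modules over them \cite[Section~5]{Sta82}.

The conjecture ends with a supplement: if $k$ is infinite and $R$ is
generated in degree one for some specialization to an $\NN$-grading,
then the $S_i$ should be generated in degree one as well.  For a finely
graded polynomial ring, this requires each $S_i$ to be generated by
variables.  Later work concentrated on this stronger statement, now
called the depth conjecture, and established it for many classes of
monomial quotients; see Herzog's survey \cite{Her}.  Duval, Goeckner,
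Klivans and Martin \cite{DGKM} then disproved it, by constructing a
Cohen--Macaulay simplicial complex that is not partitionable.  Their
example does not decide the main assertion, which allows subalgebras
such as $k[x,xy]$.  To our knowledge, that assertion has remained open
even for Stanley--Reisner rings and for Cohen--Macaulay affine
semigroup rings.

Here we prove it in general, as Theorem~\ref{t:main}.
Section~\ref{s:depth} uses the graded pieces of local cohomology to
translate the finely graded case into a problem about tiling an orthant
by half-open cones.  Section~\ref{s:tilings} solves that problem.  The
orthant is cut into handles, one for each face, and the parts of the
handles that induction cannot tile are joined in pairs.  The pairing
comes from an exact complex of top local cohomology groups.  In
Section~\ref{s:general} we reach arbitrary gradings through two kinds
of degeneration, both of which preserve depth once the module has been
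split over a sufficiently high Veronese subalgebra.

\section{Computing depth for finely graded modules}\label{s:depth}

Fix an arbitrary field~$k$.  An \bem{algebra} will be a commutative,
finitely generated, $\NN^n$-graded $k$-algebra $R$ with $R_0=k$, where
$n$ may vary.  A \bem{module} over it will be finitely generated and
$\ZZ^n$-graded.  With $\mm$ the graded maximal ideal, the inequality
$\depth M\geq t$ means that $H^i_\mm(M)=0$ for $i<t$.  We compute local
cohomology by \v Cech complexes
\[
  \Ch(f;M):\qquad 0\to M\to\bigoplus_i M_{f_i}\to
  \bigoplus_{i<j}M_{f_if_j}\to\cdots,
\]
whose cohomology depends only on the radical of the ideal $(f)$; see
\cite[Chapter~3]{BH}.

\begin{defn}
A \bem{$t$-decomposition} of $M$ is a finite list of tuples
$(\eta;f_1,\dots,f_d)$, with $d\geq t$ depending on the tuple and with
$\eta\in M$ and $f_j\in\mm$ homogeneous, such that the products
$f_1^{b_1}\cdots f_d^{b_d}\eta$, over all tuples and all $b\in\NN^d$,
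form a basis of~$M$.  The algebra $R$ is \bem{decomposing} if, for
every $t\in\NN$, each module of depth at least $t$ has a
$t$-decomposition.
\end{defn}

The $f_j$ in a tuple are automatically algebraically independent, and
$\eta\,k[f_1,\dots,f_d]$ is free.  Thus the conjecture says that every
algebra is decomposing.

\begin{lemma}\label{l:restrict}
Let $R'\to R$ be a finite homomorphism of algebras that sends degree
$a$ to degree $\iota(a)$, where $\iota$ is an injective homomorphism of
the grading groups.  Then an $R$-module $M$ is a finite direct sum of
$R'$-modules, indexed by cosets of the image of~$\iota$, each of depth
at least $\depth M$.  If they all have $t$-decompositions, then so
does~$M$.
\end{lemma}
\begin{proof}
Sort the graded pieces of $M$ by cosets.  The maximal ideal of $R'$
generates an $\mm$-primary ideal, so the local cohomology of $M$ is the
direct sum of that of the summands.  Homogeneous elements of $R'$ and
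of the summands give homogeneous elements of $R$ and~$M$.
\end{proof}

The main example is the \bem{Veronese subalgebra} $R^{(N)}$, graded by
$R^{(N)}_a=R_{Na}$.  The summands are then the modules $M^\gamma$ with
$M^\gamma_a=M_{\gamma+Na}$, where $\gamma$ runs through any set of
representatives for $\ZZ^n/N\ZZ^n$.

\begin{defn}
A \bem{sheaf} $M$ on a finite ordered set $V$ is a covariant functor
$\sigma\mapsto M_\sigma$ from the poset of subsets of $V$ to
finite-dimensional vector spaces.  For $\sigma\subseteq V$, let
\[
  C_\sigma(M)\;=\;\bigoplus_{\tau\supseteq\sigma}M_\tau
\]
be the complex with $M_\tau$ in cohomological degree $|\tau|$, whose
differential is given by the structure maps with the usual simplicial
signs.  The sheaf has \bem{depth at least~$t$} if $H^i(C_\sigma(M))=0$
for all $\sigma$ and all $i<t$.
\end{defn}

\begin{defn}
A \bem{half-open cone} of dimension $d$ is a set
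\[
  K\;=\;\{c_1v_1+\cdots+c_dv_d \mid c_i\geq0\text{ for all }i,
  \text{ and }c_i>0\text{ for }i\in J\},
\]
where $v_1,\dots,v_d\in\NN^V$ are linearly independent and
$J\subseteq\{1,\dots,d\}$.  It is \bem{open} if $J=\{1,\dots,d\}$; in
particular, $\{0\}$ is open.  A \bem{tile} for a sheaf $M$ is a pair
$(K,\eta)$ with $\eta\in M_\rho$, where $\rho$ is the support of
$\sum_{i\in J}v_i$.  Its \bem{value} at $x\in K$ is the image of $\eta$
in $M_{\supp x}$.  A \bem{$t$-tiling} of $M$ is a finite list of tiles
of dimension at least $t$ such that, for every $x\in\RR_{\geq0}^V$, the
values at $x$ of the tiles containing $x$ form a basis of $M_{\supp x}$.
\end{defn}

Sheaves are the same thing as Yanagawa's squarefree modules \cite{Yan},
and the computation of local cohomology in the next proof is the
standard one for such modules.

\begin{prop}\label{p:fine}
Suppose that, for all $t$, every sheaf of depth at least $t$ has a
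$t$-tiling.  Then $k[x_1,\dots,x_n]$, with the fine grading
$\deg x_i=e_i$, is decomposing.
\end{prop}
\begin{proof}
Let $\depth M\geq t$.  After a shift, $M$ has a presentation with all
degrees in $[0,N]^n$ for some $N\geq1$.  By Lemma~\ref{l:restrict} it
suffices to decompose $E=M^\gamma$ for $\gamma\in[0,N)^n$.  Rename the
variables $x_i^N$ as~$x_i$.  Then $E_a=0$ unless $a\in\NN^n$, and
$x_i:E_a\to E_{a+e_i}$ is bijective if $a_i\geq1$.  Write
$e_\sigma=\sum_{i\in\sigma}e_i$.  The spaces $E_\sigma=E_{e_\sigma}$
form a sheaf, and $E_a$ is identified with $E_{\supp a}$ so that
monomials act by the structure maps.

The localization of $E$ at $\prod_{i\in\tau}x_i$, taken in degree
$-e_\sigma$, is $E_\tau$ if $\tau\supseteq\sigma$ and is zero
otherwise.  Hence
\[
  H^i_\mm(E)_{-e_\sigma}\;=\;H^i(C_\sigma(E)),
\]
so the sheaf has depth at least~$t$.  Choose a $t$-tiling.  The lattice
points of a tile $(K,\eta)$ form the disjoint union of the sets
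$p+\NN v_1+\cdots+\NN v_d$, where $p$ runs over the finitely many
lattice points with $0<c_i\leq1$ for $i\in J$ and $0\leq c_i<1$ for
$i\notin J$.  Let $\eta_p\in E_p$ be the value of the tile at~$p$.  The
tuples $(\eta_p;x^{v_1},\dots,x^{v_d})$ form a $t$-decomposition.
\end{proof}

\section{Local cohomology and tilings of the orthant}\label{s:tilings}

\begin{thm}\label{t:tiling}
Every sheaf of depth at least $t$ has a $t$-tiling.
\end{thm}

The proof rests on two geometric lemmas and one algebraic lemma.  Let
$P\subseteq\RR^V_{\geq0}$ be a rational polyhedral cone, defined in its
linear span by inequalities $\ell_1,\dots,\ell_r\geq0$.  Given $\xi$ in
that span with all $\ell_i(\xi)\neq0$, set
\[
  P^\xi\;=\;\{x\in P\mid \ell_i(x)>0\text{ whenever }\ell_i(\xi)<0\}.
\]
Every half-open cone has this form, and it is open exactly when
$-\xi\in P$.  The first lemma is the familiar half-open decomposition;
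see \cite{KV}.

\begin{lemma}\label{l:visible}
Given a rational triangulation of $P$, the set $P^\xi$ is a disjoint
union of half-open cones whose closures are the maximal cones of the
triangulation.  If $-\xi\notin P$, then none of them is open.
\end{lemma}
\begin{proof}
Perturb $\xi$, keeping the signs of the $\ell_i(\xi)$, so that it lies
in the span of no wall of the triangulation.  A point $x$ lies in
$P^\xi$ if and only if $x+\varepsilon\xi\in P$ for all small
$\varepsilon>0$.  In that case $x+\varepsilon\xi$ is interior to a
unique maximal cone~$Q$.  So $P^\xi$ is the disjoint union of the
sets~$Q^\xi$, and $Q^\xi$ is open only if $-\xi\in Q$.
\end{proof}

Denote by $\|x\|$ the largest coordinate of a nonnegative vector~$x$,
with the value $0$ if $x$ has no coordinates.

\begin{lemma}\label{l:handle}
Let $B=P^\xi\subseteq\RR_{\geq0}^\sigma$ have positive dimension, and
let $K\subseteq\RR_{\geq0}^{V\minus\sigma}$ be a half-open cone.  If
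$0\notin B$, or if $K$ is not open, then
\[
  B*K\;=\;\{(x,y)\in B\times K\mid 2\|y\|<\|x\|\}
\]
is a finite disjoint union of half-open cones of dimension
$\dim B+\dim K$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{l:visible} to split $B$ and $K$ into half-open cones on
which $\|\cdot\|$ is linear.  Either hypothesis is inherited by the
pieces.  So we may assume that $B$ and $K$ are half-open cones, with
coordinates $c_i$ and~$c'_j$, and that the last inequality reads
$\ell>0$, where $\ell=\sum a_ic_i-\sum b_jc'_j$ and all $a_i,b_j>0$.
By Lemma~\ref{l:visible}, it is enough to find a vector on which $\ell$
is negative, the strictly constrained coordinates are negative, and the
other coordinates are positive.  If $0\notin B$, then some $c_i$ is
strictly constrained, and we make it very negative.  If $K$ is not
open, then some $c'_j$ is not strictly constrained, and we make it very
positive.
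\end{proof}

The case that Lemma~\ref{l:handle} omits, where $B$ is closed and $K$
is open, will be avoided by means of a matching.  Suppose that $M$ is a
sheaf of depth at least $t$ satisfying
\begin{equation}\label{e:pure}
  M_\varnothing=0\qquad\text{and}\qquad
  M_\tau=0\ \text{ for }|\tau|>t.
\end{equation}
Put $H_\sigma=H^t(C_\sigma(M))$.  This is a quotient of the sum of the
spaces $M_F$ with $F\supseteq\sigma$ and $|F|=t$.  For
$\sigma\subseteq\tau$, the inclusion $C_\tau(M)\subseteq C_\sigma(M)$
induces a map $H_\tau\to H_\sigma$, which takes the class of $v\in M_F$
to the class of~$v$.  Fix a basis of each such~$M_F$.  A \bem{triple}
$(\sigma,\tau,v)$ consists of a basis vector $v$ of some $M_F$ and sets
$\sigma\subset\tau\subseteq F$ with $|\tau|=|\sigma|+1$.  We say that
it \bem{involves} $\sigma$ and~$\tau$.  The next lemma is in the spirit
of Stanley's matching theorem for acyclic complexes \cite{Sta93}.

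\begin{lemma}\label{l:match}
There is a set $\TT$ of triples such that, for every $\rho\subseteq V$,
the classes of the vectors $v$ of the triples in $\TT$ involving $\rho$
form a basis of~$H_\rho$.
\end{lemma}
\begin{proof}
The inclusions, with the signs of the simplicial boundary map, give a
sequence of complexes
\[
  \cdots\to\bigoplus_{|\sigma|=2}C_\sigma(M)\to
  \bigoplus_{|\sigma|=1}C_\sigma(M)\to C_\varnothing(M)\to0.
\]
The copies of $M_\tau$ in it form the tensor product of $M_\tau$ with
the augmented chain complex of the simplex~$\tau$.  Since
$M_\varnothing=0$, the sequence is exact.  Each $C_\sigma(M)$ has
cohomology only in degree~$t$, so the induced complex
$\bigoplus_\sigma H_\sigma$ is exact too.

Let $W=\bigoplus_\sigma H_\sigma^*$ be the dual complex, with
differential~$\delta$.  Evaluation on classes of basis vectors gives
functionals $z\mapsto z_{\sigma,v}$ that embed $W$ in a coordinate
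space, and
\[
  (\delta z)_{\tau,v}\;=\;\sum_{j\in\tau}\pm z_{\tau\minus j,\,v}.
\]
Split $W=W_0\oplus W_1$ by the parity of~$|\sigma|$.  By exactness, the
two parts have the same dimension.  Extend scalars by independent
indeterminates $c_{\sigma,v}$, and set
$b(z,w)=\sum c_{\sigma,v}z_{\sigma,v}w_{\sigma,v}$.  The restriction of
$b$ to any subspace defined over $k$ is nondegenerate.  Indeed, by the
Cauchy--Binet formula its Gram determinant is a sum of distinct
monomials in the $c_{\sigma,v}$, whose coefficients are the squares of
the Pl\"ucker coordinates of the subspace.

We claim that the pairing
\[
  \beta(z,w)\;=\;b(\delta z,w)+b(z,\delta w),
  \qquad z\in W_0,\ w\in W_1,
\]
is perfect.  Suppose that $\beta(z,\cdot)=0$.  Taking
$w\in W_1\cap\im\delta$ shows that $\delta z$ is orthogonal to this
subspace, so $\delta z=0$.  By exactness $z\in W_0\cap\im\delta$, and
now $b(z,\delta w)=0$ for all $w\in W_1$ forces $z=0$.

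On the other hand, $\beta$ is a linear combination of rank one forms,
one for each triple.  The form for $(\sigma,\tau,v)$ is the product of
the functionals indexed by $(\sigma,v)$ and $(\tau,v)$, one of which
lives on $W_0$ and the other on~$W_1$.  Applying Cauchy--Binet to
$\det\beta\neq0$ produces a set $\TT$ of triples whose functionals form
a basis of $W_0^*$ and also a basis of~$W_1^*$.  The functional indexed
by $(\rho,v)$ is the class of $v$ in the summand $H_\rho$ of~$W^*$, so
$\TT$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tiling}]
We use induction on~$t$.  Every sheaf has a $0$-tiling, made of the
open orthants $\RR_{>0}^\tau$ paired with basis vectors of~$M_\tau$.
So let $t\geq1$.  Note that $t$-tilings of a subsheaf and of the
quotient by it combine to a $t$-tiling of $M$, by lifting vectors.

First we arrange that \eqref{e:pure} holds.  The spaces $M_\tau$ with
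$|\tau|>t$ form a subsheaf, which is $t$-tiled by open orthants, and
the quotient still has depth at least~$t$.  So assume that these spaces
vanish.  Suppose that $0\neq\eta\in M_\varnothing$.  For $|\sigma|<t$
the map $M_\sigma\to\bigoplus_{j\notin\sigma}M_{\sigma\cup j}$ is
injective, so $\eta$ has nonzero image in some $M_F$ with $|F|=t$.  A
functional on $M_F$ that is nonzero on this image defines a surjection
from $M$ to the sheaf that is $k$ on the subsets of $F$ and zero
elsewhere.  That sheaf has depth at least $t$ and is tiled by the
single cone~$\RR_{\geq0}^F$.  The kernel has depth at least $t$, by the
long exact sequence.  Repeating this step reduces us to
$M_\varnothing=0$.

Choose $\TT$ as in Lemma~\ref{l:match}, and fix $\sigma\neq\varnothing$
with $|\sigma|\leq t$.  Define a sheaf $N^\sigma$ on $V\minus\sigma$ by
\[
  N^\sigma_\rho\;=\;M_{\sigma\cup\rho}\big/
  \langle v\in M_{\sigma\cup\rho}\mid
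  v\text{ belongs to a triple of $\TT$ involving }\sigma\rangle.
\]
The denominator is zero unless $|\sigma\cup\rho|=t$.  Up to signs and a
shift by $|\sigma|$, the complex $C_\rho(N^\sigma)$ is the quotient of
$C_{\sigma\cup\rho}(M)$ by the span of those chosen vectors $v$ that
lie in it.  Their classes are independent in $H_{\sigma\cup\rho}$,
because they are independent in~$H_\sigma$.  Passing to the quotient
therefore creates no cohomology in degree $t-1$, and $N^\sigma$ has
depth at least $s=t-|\sigma|$.  Moreover $C_\varnothing(N^\sigma)$ is
exact, because the chosen classes span~$H_\sigma$.

By induction $N^\sigma$ has an $s$-tiling.  All its tiles have
dimension exactly~$s$, since $N^\sigma_\rho=0$ for $|\rho|>s$.  None of
them is open.  To see this, apply the Euler characteristic with compact
supports to the identity of functions
$\dim N^\sigma_{\supp y}=\sum_K\mathbf 1_K(y)$.  The left side gives
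$\sum_\rho(-1)^{|\rho|}\dim N^\sigma_\rho=0$.  On the right side, an
open tile contributes $(-1)^s$ and any other tile contributes~$0$.

Now we cut the orthant into handles.  For $x\neq0$, let
$S(x)=\{i\mid 2x_i\geq\|x\|\}$.  Write
\[
  B_\sigma\;=\;\{x\in\RR^\sigma\mid
  2x_i\geq x_l\text{ for all }i,l\in\sigma\}.
\]
A point $(x,y)\in\RR_{\geq0}^\sigma\times\RR_{\geq0}^{V\minus\sigma}$
is nonzero with $S(x,y)=\sigma$ if and only if $x\in B_\sigma$ and
$2\|y\|<\|x\|$.  We use regions of two kinds, each carrying a vector.

(i) For each $\sigma$ as above and each tile $(K,\eta)$ of $N^\sigma$,
take the region $B_\sigma*K$, with a lift of $\eta$ to~$M$.  Since $K$
is not open, Lemma~\ref{l:handle} applies to it.

(ii) For each $(\sigma,\tau,v)\in\TT$, with $\tau=\sigma\cup j$ and
$v\in M_F$, take the region
\[
  \{x\mid \supp x=F,\text{ and }S(x)=\sigma\text{ or }S(x)=\tau\},
\]
with the vector~$v$.  Here $\sigma$ may be empty.  This region equals
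$A*\RR_{>0}^{F\minus\tau}$, where
\[
  A\;=\;\{x\in\RR^\tau\mid x_j>0,\text{ and }
  2x_i\geq x_l\text{ for all }i\in\sigma,\ l\in\tau\}.
\]
The set $A$ has the form $P^\xi$ with $\xi=e_\sigma-e_j$, and
$0\notin A$.  So Lemma~\ref{l:handle} applies again.

Thus every region is a finite disjoint union of half-open cones of
dimension~$t$, which become tiles when equipped with the images of the
region's vector.  Consider a point $x\neq0$, and put $\sigma=S(x)$.  If
$|\sigma|>t$, then $M_{\supp x}=0$ and no region contains~$x$.
Otherwise, the regions of kind~(i) containing $x$ give a lift of a
basis of $N^\sigma_{\supp x\minus\sigma}$.  Those of kind~(ii) give
exactly the independent vectors that were factored out of $M_{\supp x}$
to form this quotient.  Together they give a basis of $M_{\supp x}$.
Finally, no region contains the origin, and $M_\varnothing=0$.
\end{proof}

A pure simplicial complex is \bem{partitionable} if its face poset is a
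disjoint union of intervals whose top elements are facets.  The
subdivision in the following statement cannot be omitted \cite{DGKM}.

\begin{cor}
Every simplicial complex $\Delta$ that is Cohen--Macaulay over some
field has a partitionable geometric subdivision.
\end{cor}
\begin{proof}
Let $t=1+\dim\Delta$, and let $M$ be $k$ on the faces of $\Delta$ and
zero elsewhere.  For a face $\sigma$, the complex $C_\sigma(M)$ is the
shifted reduced cochain complex of its link, so $M$ has depth at least
$t$ by Reisner's criterion.  A $t$-tiling partitions the cone over
$\Delta$ into half-open cones.  Subdivide $\Delta$ rationally so that
the closure of each of them is a union of cones over faces, and apply
Lemma~\ref{l:visible} to each.  Every resulting half-open cone is the
union of the relative interiors of the cones in an interval below a
facet.
\end{proof}

\section{Decompositions in the general case}\label{s:general}

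\begin{thm}\label{t:main}
Let $R$ be a finitely generated commutative $\NN^n$-graded algebra over
a field $k=R_0$, and let $M$ be a finitely generated $\ZZ^n$-graded
$R$-module.  Then $M=\eta_1S_1\oplus\cdots\oplus\eta_rS_r$ as a vector
space, where each $\eta_i$ is homogeneous, each $S_i\subseteq R$ is
generated by at least $\depth M$ algebraically independent homogeneous
elements, and $\eta_iS_i$ is free of rank one over~$S_i$.
\end{thm}

\begin{remark}
Any Gr\"obner degeneration makes $M$ finely graded, but it may lower
the depth.  The three lemmas below replace it by a sequence of
degenerations that do not.
\end{remark}

Call a polynomial ring \bem{standard} if the degree of each variable is
a unit vector.  The variables of degree $e_i$ form its $i^{\rm th}$
\bem{block}, which may be empty.

\begin{lemma}\label{l:standard}
Every standard polynomial ring is decomposing.
\end{lemma}
\begin{proof}
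Use induction on the number of variables minus the number of nonempty
blocks.  When this is zero, discard the empty blocks by
Lemma~\ref{l:restrict}, and apply Proposition~\ref{p:fine} and
Theorem~\ref{t:tiling}.

Otherwise, let $X$ be a block with at least two variables, and let
$\depth M\geq t$.  Shift $M$ so that its $X$-degrees are nonnegative.
By graded prime avoidance, there is a nonzero form $x\in k[X]$ of
positive degree lying in no associated prime of $M$ that does not
contain~$X$.  Then $(0:_Mx)$ is killed by a power of $(X)$, so it
vanishes in large $X$-degree.  Extend $x$ to a homogeneous system of
parameters $x,z_1,\dots,z_r$ of $k[X]$.  After taking powers, these
forms have a common degree~$D$, and multiplication by $x$ is injective
on $M$ in $X$-degrees at least~$D$.

Let $T$ be the subring generated by $y=x^2$, the $z_l^2$, and the
variables outside~$X$.  After rescaling degrees, it is standard with
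the same block sizes.  As a $T$-module, $M$ is the direct sum of
$E_0,\dots,E_{2D-1}$, where $E_c$ collects the $X$-degrees congruent to
$c$ modulo~$2D$.  By Lemma~\ref{l:restrict}, each $E=E_c$ has depth at
least~$t$, and it suffices to decompose~$E$.  Set $L=xE_{c+D}$ if
$c<D$, and $L=E$ if $c\geq D$.  In both cases
\[
  yE\subseteq L\subseteq E,\qquad \depth L\geq t,\qquad
  y\text{ is a nonzerodivisor on }L.
\]

Let $G=\bigoplus_{j\geq0}G_j$ be the associated graded module of the
filtration $E\supseteq L\supseteq yL\supseteq y^2L\supseteq\cdots$.  It
is finitely generated over $T$, with an extra grading in which $y$ has
degree $1$ and the other variables have degree~$0$.  After a change of
coordinates in the grading group, $y$ forms a block by itself.  We
claim that $\depth G\geq t$.  In extra degree $j$, the complex
$\Ch(y;G)$ is exact for $j>0$, while it is
\[
  \big[\,0\to L/yL\,\big]\ \text{ for }j<0,\qquad
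  \big[\,E/L\xrightarrow{\;y\;}L/yL\,\big]\ \text{ for }j=0,
\]
in cohomological degrees $0$ and~$1$.  So $H^i_\mm(G)_j$ is the local
hypercohomology of this complex with respect to the variables other
than~$y$.  We may use all of $\mm$ instead, viewing the terms as
$T$-modules killed by~$y$.  The first complex is quasi-isomorphic to
$[L\xrightarrow{y}L]$, and the second to $[E\xrightarrow{y}L]$.  Since
$E$ and $L$ have depth at least $t$, the claim follows.

By induction $G$ has a $t$-decomposition.  Lift its elements $\eta$ to
homogeneous elements of~$E$.  The filtration is finite in each degree,
so the result is a $t$-decomposition of~$E$.
\end{proof}

To pass from an arbitrary algebra $R$ to a standard polynomial ring, we
subdivide the orthant of degrees.  Fix indices $i\neq j$, and define
the \bem{weight} of a degree $a\in\ZZ^n$ to be $a_i-a_j$.  The
injection
\[
  \ZZ^n\to\ZZ^{n+1},\qquad
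  a\mapsto a-\min(a_i,a_j)\,(e_i+e_j-e_{n+1}),
\]
takes $\NN^n$ into $\NN^{n+1}$, and it is additive on each of the
half-spaces of nonnegative and of nonpositive weight.  The \bem{cut}
$R^\flat$ is the vector space~$R$, regraded by this injection, in which
the product of an element of positive weight and one of negative weight
is declared to be zero.  All other products are unchanged.  The same
rule turns a module $M$ into an $R^\flat$-module~$M^\flat$.  These are
the associated graded objects for the filtration by $\min(a_i,a_j)$.
By Gordan's lemma, the parts $R_{\geq0}$ and $R_{\leq0}$ of nonnegative
and nonpositive weight are finitely generated algebras, and $M_{\geq0}$
and $M_{\leq0}$ are finite over them.  So $R^\flat$ and $M^\flat$ are
finitely generated.  Note that $(R^{(N)})^\flat=(R^\flat)^{(N)}$.

\begin{lemma}\label{l:cut}
If all Veronese subalgebras of $R^\flat$ are decomposing, then so are
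all Veronese subalgebras of~$R$.
\end{lemma}
\begin{proof}
The hypothesis passes to Veronese subalgebras of $R$, so it is enough
to treat $R$ itself.  Choose finite sequences $u$, $p$, $q$ of
homogeneous elements of~$\mm$, of zero, positive and negative weight
respectively, such that $u,p$ generate $R_{\geq0}$ and $u,q$
generate~$R_{\leq0}$.  Let $\depth M\geq t$.  Subscripts $w$ will
denote weights.  Assume at first that
\begin{equation}\label{e:vanish}
  \Ch(p;M)_w\text{ is exact for }w>0,\qquad
  \Ch(q;M)_w\text{ is exact for }w<0.
\end{equation}
We show that then $\depth M^\flat\geq t$.

Write $\Ch_+$ for the part of a \v Cech complex in positive
cohomological degrees.  The terms of $\Ch(u,p,q;M)$ in which some $p_l$
and some $q_m$ are both inverted form an exact subcomplex, because a
product of powers of $p_l$ and $q_m$ has weight zero and so lies in the
ideal~$(u)$.  Hence $H^*_\mm(M)$ is the cohomology of the quotient
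\[
  K(M)\;=\;\Ch\big(u;\ M\oplus\Ch_+(p;M)\oplus\Ch_+(q;M)\big),
\]
whose differential includes the two localization maps out of~$M$.  The
same holds for~$M^\flat$, where the discarded terms vanish.

Inverting an element of positive weight in $M$, in $M_{\geq0}$, or in
$M^\flat$ gives the same result, and similarly for negative weight.  So
$K(M)$ and $K(M^\flat)$ have the same terms.  The only difference is
that, for $M^\flat$, the map to $\Ch_+(q;M)$ is zero in positive weight
and the map to $\Ch_+(p;M)$ is zero in negative weight.  In weight $0$
the two complexes coincide.  In weight $w>0$, both contain the
subcomplex $\Ch(u;\Ch_+(q;M))_w$ with quotient $\Ch(u,p;M)_w$, which is
exact by~\eqref{e:vanish}.  The case $w<0$ is symmetric.  Thus $K(M)$
and $K(M^\flat)$ have isomorphic cohomology, and
$\depth M^\flat\geq t$.

For an arbitrary $M$, the conditions in \eqref{e:vanish} hold once
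$|w|$ is large.  Indeed, $\Ch(p;M)_w=\Ch(p;M_{\geq0})_w$ for $w\geq0$,
and the local cohomology of a finite graded module over a Noetherian
$\NN$-graded ring, with support in the irrelevant ideal, vanishes in
high degrees.  Take $N$ large, and choose representatives $\gamma$ for
$\ZZ^n/N\ZZ^n$ whose weights are at most $N/2$ in absolute value.
Positive weights of $M^\gamma$ then come from weights at least $N/2$
of~$M$.  The elements of positive weight in $R^{(N)}$ generate an ideal
of $R$ with the same radical as~$(p)$.  The corresponding statements
hold for negative weights, so each $M^\gamma$ satisfies
\eqref{e:vanish} over~$R^{(N)}$.

Consequently $(M^\gamma)^\flat$ has depth at least $t$, and by
hypothesis it has a $t$-decomposition over $(R^\flat)^{(N)}$.  A cut
does not change which elements are homogeneous, and a nonzero product
of homogeneous elements in the cut equals the original product.  So the
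same list is a $t$-decomposition of~$M^\gamma$.
Lemma~\ref{l:restrict} finishes the proof.
\end{proof}

Call an algebra \bem{axial} if it is finite over a subalgebra generated
by homogeneous elements whose degrees lie on coordinate axes.  The
subdivision argument in the next proof is due to De~Concini and Procesi
\cite{DP}.

\begin{lemma}\label{l:axial}
Every algebra becomes axial after finitely many cuts.
\end{lemma}
\begin{proof}
Start with the fan of faces of $\RR_{\geq0}^n$, with ray generators
$e_1,\dots,e_n$.  An \emph{edge subdivision} of a simplicial fan is the
stellar subdivision at $v_i+v_j$, where $v_i$ and $v_j$ generate a
two-dimensional cone.  To each edge subdivision associate the cut with
indices $i,j$.  A sequence of them leads to a fan $\Sigma$ and an
algebra~$R^\Sigma$.  By induction, $R^\Sigma$ is the vector space $R$,
with $R_a$ placed in the degree that lists the coordinates of $a$ in a
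cone of $\Sigma$ containing it.  Elements whose degrees lie in a common
cone multiply as they do in~$R$.

Given an integral linear form $\ell$, finitely many edge subdivisions
make $\ell$ nonnegative or nonpositive on each cone.  To see this, call
an edge bad if $\ell(v_i)>0>\ell(v_j)$, and subdivide a bad edge for
which the gap $\ell(v_i)-\ell(v_j)$ is largest.  Put $v=v_i+v_j$.  If a
new edge has $\ell(v)>0>\ell(v_l)$, then $v_i$ and $v_l$ formed a bad
edge with a larger gap.  The same holds with the signs reversed and
$v_j$ in place of~$v_i$.  So the number of bad edges of largest gap
drops, and the process terminates.

Let $r_1,\dots,r_s\in\mm$ be homogeneous generators of~$R$.  Each cone
spanned by a subset of their degrees is defined by finitely many
integral inequalities $\ell\geq0$.  Treat all these forms in turn to
obtain~$\Sigma$.  Let $\bb\subseteq R^\Sigma$ be the ideal generated by
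the elements whose degrees are nonzero and lie on rays of~$\Sigma$.

Consider a nonconstant monomial $r$ in $r_1,\dots,r_s$.  Its degree $a$
lies in the relative interior of a cone $\rho\in\Sigma$.  By the choice
of $\Sigma$, the cone spanned by the degrees of the $r_l$ occurring in
$r$ contains all of~$\rho$.  Hence some monomial $g$ in these same
$r_l$ has nonzero degree on a ray of~$\rho$.  For large $m$ we can
write $r^m=gg'$, where $g'$ is a monomial of degree
$ma-\deg g\in\rho$.  This equation also holds in~$R^\Sigma$, so $r$ is
nilpotent modulo~$\bb$.  Such monomials span the maximal ideal of
$R^\Sigma$.  Therefore $R^\Sigma/\bb$ has finite dimension, and
$R^\Sigma$ is axial by the graded Nakayama lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that $R$ is axial.  Raising finitely many elements on the
axes to suitable powers gives a finite graded homomorphism from a
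standard polynomial ring to some~$R^{(N)}$.  So $R$ is decomposing, by
Lemmas~\ref{l:standard} and~\ref{l:restrict}.  Its Veronese subalgebras
are axial as well, and hence decomposing.

For general $R$, Lemma~\ref{l:axial} gives a finite sequence of cuts
ending in an axial algebra.  Applying Lemma~\ref{l:cut} to these cuts
in reverse order shows that $R$ is decomposing.  For $M\neq0$, take
$t=\depth M$.
\end{proof}

In the setting that led Stanley to the conjecture, the theorem takes
the following form.

\begin{cor}
Let $Q\subseteq\NN^n$ be a finitely generated monoid, and let
$E\subseteq\ZZ^n$ be a finite union of translates of~$Q$.  If the
$k[Q]$-module $k[E]$ has depth at least~$t$, then $E$ is a finite
disjoint union of translates of free submonoids of $Q$ of rank at
least~$t$.  This applies to $E=Q$, and to the set of solutions in
$\NN^n$ of any inhomogeneous system of linear Diophantine equations,
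with $Q$ the monoid of solutions of the homogeneous system.
\end{cor}
\begin{proof}
Homogeneous elements of $k[Q]$ and $k[E]$ are scalar multiples of
monomials, so this is Theorem~\ref{t:main} for $R=k[Q]$ and $M=k[E]$.
\end{proof}

\end{document}
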